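\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ma}{\mathrm{M}}
\newcommand{\ssl}{\mathfrak{sl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\ch}{\operatorname{char}}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}

\title[Multilinear maps with constants]{Multilinear maps with constants and the L'vov--Kaplansky conjecture for large matrices over every field}
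\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be any field, finite or infinite, and let $f$ be a non-zero multilinear polynomial of degree $m$ over $K$. We prove that the image of $f$ on $\Ma_n(K)$ is $\ssl_n(K)$ or $\Ma_n(K)$ once $n$ exceeds a bound depending only on $m$. This was known for the field of complex numbers. We also show that the image contains $\ssl_n(K)$ for $n\ge Cm^{12}$, which is Mesyan's conjecture with a polynomial threshold, and obtain a surjectivity theorem for matrices over arbitrary division rings.
\end{abstract}

\maketitle

\section*{Introduction}

{\it Multilinear maps.} A polynomial in non-commuting variables over a field $K$ is {\it multilinear} of degree $m$ if it has the form
$$
f=\sum_{\sigma\in S_m}\la_\sigma x_{\sigma(1)}\cdots x_{\sigma(m)},\qquad \la_\sigma\in K.
$$
It induces a map $\Ma_n(K)^m\to\Ma_n(K)$, whose image is denoted by $f(\Ma_n(K))$. The L'vov--Kaplansky conjecture asserts that this image is a vector space, for every field $K$ and every $n$ (see \cite{KMRY}, \cite{BM} for surveys). Mesyan \cite{Me} conjectured that for $f\ne0$ and $n\ge m-1$ the image contains the space $\ssl_n(K)$ of matrices of trace zero, again over every field. Both conjectures are modelled on the commutator, which was treated by Shoda \cite{Sh} in characteristic zero and by Albert and Muckenhoupt \cite{AM} in general.

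The first conjecture was proved for $n=2$ and quadratically closed $K$ by Kanel-Belov, Malev and Rowen \cite{KMR}, and for $m=3$ and algebraically closed $K$ of characteristic zero by Vitas \cite{V3}, following Dykema and Klep \cite{DK}. The second is known for $m\le4$ under restrictions on the field \cite{Me}, \cite{BW}, \cite{FMS}. In arbitrary degree, Vitas \cite{V2} showed that over an infinite field a matrix of trace zero becomes a value after it is bordered by sufficiently many zeros. Bre\v sar and Vol\v ci\v c \cite{BV} showed that a large complex matrix of trace zero is a difference of two values.

The closest earlier result is that of the recent preprint \cite{As}: for $K=\mathbb C$ the image is a vector space whenever $n$ is large in terms of $m$. This does not decide the question over $\Q$, over $\mathbb R$, or over a field of given positive characteristic. Indeed, a solution of $f=Z$ over an extension of $K$ of degree $r$ yields over $K$ only the value $Z\otimes I_r$.

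\bigskip

{\it Arbitrary fields.} We settle the L'vov--Kaplansky problem for large matrices over all fields (Theorem \ref{th:main}):

\smallskip
\noindent{\it For every $m$ there is $N(m)$ such that, for every field $K$, every non-zero multilinear $f$ of degree $m$ over $K$ and every $n\ge N(m)$, the set $f(\Ma_n(K))$ is $\ssl_n(K)$ if $f$ is a sum of commutators, and is $\Ma_n(K)$ otherwise.}
\smallskip

The proof is quantitative. There is an absolute constant $C$ such that the conclusion of Mesyan's conjecture holds over every field for $n\ge Cm^{12}$, and in characteristic zero one may take $N(m)=Cm^{25}$. If $f$ is not a sum of commutators, it is also surjective on $\Ma_n(\Dd)$ for every division algebra $\Dd$ over $K$ and $n\ge N(m)$ (Corollary \ref{cor:div}). We prove nothing for $n$ small compared with $m$, and in that range both conjectures remain open.

\bigskip

{\it Constants and adjugates.} Our starting point is a method of Gordeev, Kunyavski\u\i\ and Plotkin \cite{GKP}. They study word maps with general constants, replace inverse matrices by adjugates so that the equations extend to singular matrices, and compare the resulting hypersurfaces with the determinant hypersurface. In their last remark they suggest bringing representation varieties to bear on polynomial maps of algebras.

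We regard all variables of $f$ but one as constants. What remains is a linear operator $L$. For block triangular constants, the equation $f=Z$ splits into three linear systems, provided that one corner of $Z$ is a suitable matrix of rank one (Section \ref{s1}). Linearity is the reason why the field plays no role. The obstruction to solving these systems involves $L^{-1}$. We replace $L^{-1}$ by the adjugate of $L$ and restrict to the components of the hypersurface $\det L=0$, whose points correspond to representations of the algebra with the single relation $f$. On the relevant components the adjugate has rank one (Section \ref{s2}). This forces the obstruction to vanish for general constants (Section \ref{s3}) and gives all non-scalar values (Section \ref{s4}). Scalar values need separate constructions (Section \ref{s5}).

We use evaluations at clock and shift matrices. These are a standard device, and roots of unity also figure in \cite{As}.

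\bigskip

{\it Notation and conventions.}

\medskip

The case $m=1$ is trivial, so we assume $m=d+1\ge2$ and call the variables $x_1,\dots,x_d,y$. Thus
$$
f=\sum\la_{U,V}\,UyV\ne0,
$$
where $U,V$ are words, possibly empty, such that $UV$ is a permutation of $x_1\cdots x_d$. We put $\tau_W=\sum_{VU=W}\la_{U,V}$ and call $f$ {\it traceless} if all $\tau_W$ vanish. This means that $f$ is a sum of commutators, and then its values on $\Ma_n(K)$ have trace zero.

For a word $U=x_{i_1}\cdots x_{i_k}$ we put $|U|=k$, $e(U)=i_1+\dots+i_k$ and $t^U=t_{i_1}\cdots t_{i_k}$.

A {\it tuple of size $n$} is a $d$-tuple $a$ of $n\times n$ matrices, and $U(a)$ is the value of $U$ at $a$.

We fix an algebraically closed field $\Omega\supset K$ of infinite transcendence degree. A collection of matrices over $\Omega$ is {\it generic} over a subfield $F$ if its entries are algebraically independent over $F$. Such subfields are always finitely generated over $K$. A {\it general} point of an irreducible variety is a point of a suitable dense open subset.

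The adjugate of a linear operator $L$ is denoted by $\adj L$. All constants implied by $O(\cdot)$ are absolute.

\section{Multilinear maps with constants}\label{s1}

In Sections \ref{s1}--\ref{s4} the variables are named so that $x_1\cdots x_dy$ occurs in $f$. Then $g=\sum_U\la_{U,1}U$ is a non-zero polynomial.

Let $a,b$ be tuples of sizes $n_1,n_2$. Define an operator on $n_1\times n_2$ matrices, and its determinant, by
$$
L(a,b)Y=\sum\la_{U,V}\,U(a)\,Y\,V(b),\qquad \Delta(a,b)=\det L(a,b).
$$
Note that $L(a,0)Y=g(a)Y$. The transpose of $L(a,a)$ with respect to the trace form is $L^\vee(a)\xi=\sum\la_{U,V}V(a)\xi U(a)$. We denote its kernel by $\Cc(a)$.

Substitute in $f$ the block matrices
$$
x_j=\begin{pmatrix}a_j&0\\ D_j&b_j\end{pmatrix},\qquad
y=\begin{pmatrix}Y_{11}&Y\\ Y_{21}&Y_{22}\end{pmatrix}.
$$
Since $y$ occurs once in each monomial, the blocks of the value are
\begin{equation}\label{eq:blocks}
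\begin{aligned}
f_{12}&=L(a,b)Y,\\
f_{11}&=L(a,a)Y_{11}+\sum_j\sum_{V=V'x_jV''}\la_{U,V}\,U(a)YV'(b)D_jV''(a),\\
f_{22}&=L(b,b)Y_{22}+\sum_j\sum_{U=U'x_jU''}\la_{U,V}\,U'(b)D_jU''(a)YV(b),\\
f_{21}&=L(b,a)Y_{21}+(\text{terms not involving }Y_{21}).
\end{aligned}
\end{equation}
For $\xi\in\Ma_{n_1}$, $\eta\in\Ma_{n_2}$ define the following operators, which also depend on $a$ and $b$:
\begin{align*}
A_j(\xi)Y&=\sum_{V=V'x_jV''}\la_{U,V}\,V''(a)\,\xi\,U(a)\,Y\,V'(b),\\
B_j(\eta)Y&=\sum_{U=U'x_jU''}\la_{U,V}\,U''(a)\,Y\,V(b)\,\eta\,U'(b).
\end{align*}
Then
\begin{multline}\label{eq:dual}
\tr(\xi f_{11})+\tr(\eta f_{22})=\tr\bigl(Y_{11}L^\vee(a)\xi\bigr)+\tr\bigl(Y_{22}L^\vee(b)\eta\bigr)\\
+\sum_j\tr\bigl(D_j\,(A_j(\xi)+B_j(\eta))Y\bigr).
\end{multline}

\begin{lemma}\label{lem:sum}
If $\xi\in\Cc(a)$ and $\eta\in\Cc(b)$, then for every $Y$
\begin{align*}
\sum_j\bigl(a_j\cdot A_j(\xi)Y-A_j(\xi)Y\cdot b_j\bigr)&=-\xi\cdot L(a,b)Y,\\
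\sum_j\bigl(a_j\cdot B_j(\eta)Y-B_j(\eta)Y\cdot b_j\bigr)&=L(a,b)Y\cdot\eta.
\end{align*}
\end{lemma}

\begin{proof}
For a single monomial $UyV$ the two sums telescope to
$$
V(a)\xi U(a)Y-\xi U(a)YV(b),\qquad U(a)YV(b)\eta-YV(b)\eta U(b).
$$
Multiply by $\la_{U,V}$, add, and use $L^\vee(a)\xi=0$, $L^\vee(b)\eta=0$.
\end{proof}

Let $v$ be a column of height $n_1$ and $\ph$ a row of length $n_2$. Denote by $\Rr(a,v;b,\ph)$ the space of pairs $(\xi,\eta)\in\Cc(a)\times\Cc(b)$ such that
\begin{equation}\label{eq:R}
\bigl(A_j(\xi)+B_j(\eta)\bigr)\,\adj L(a,b)\,(v\ph)=0,\qquad j=1,\dots,d.
\end{equation}
If $\Delta(a,b)\ne0$, the adjugate may be replaced by the inverse, and Lemma \ref{lem:sum} shows that each such pair satisfies
\begin{equation}\label{eq:eig}
\xi\,v\ph=v\ph\,\eta .
\end{equation}
A pair is {\it trivial} if it equals $(cI,cI)$, where $c$ is arbitrary for traceless $f$, and $c=0$ otherwise. By \eqref{eq:dual}, trivial pairs always lie in $\Rr(a,v;b,\ph)$.

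\begin{definition}
A quadruple $(a,v;b,\ph)$ with $v\ne0$, $\ph\ne0$ is {\it regular of type $(n_1,n_2)$} if $g(a)$, $g(b)$, $L(a,b)$, $L(b,a)$ are invertible and $\Rr(a,v;b,\ph)$ consists of trivial pairs.
\end{definition}

Regularity is unaffected by field extensions and by changes of basis in the two blocks.

\begin{prop}\label{pr:solve}
Let $(a,v;b,\ph)$ be a regular quadruple over $K$, and let $\mathcal A$ be a unital $K$-algebra. Let $Z\in\Ma_{n_1+n_2}(\mathcal A)$ have upper right block $Z_{12}=v\ph$. If $f$ is traceless, assume that the diagonal entries of $Z$ add up to zero. Then $Z\in f(\Ma_{n_1+n_2}(\mathcal A))$.
\end{prop}

\begin{proof}
Put $Y=L(a,b)^{-1}(v\ph)$, so that $f_{12}=Z_{12}$. Over $K$, the map
$$
(Y_{11},Y_{22},D_1,\dots,D_d)\mapsto(f_{11},f_{22})
$$
is linear. By \eqref{eq:dual}, the annihilator of its image is $\Rr(a,v;b,\ph)$. Hence the image consists of all pairs of total trace zero if $f$ is traceless, and of all pairs otherwise. As $a,b,Y$ have entries in $K$, the corresponding map over $\mathcal A$ is obtained by tensoring with $\mathcal A$. So we can arrange $f_{11}=Z_{11}$ and $f_{22}=Z_{22}$. Finally, $Y_{21}$ occurs only in $f_{21}$, and $L(b,a)$ is invertible, so we can arrange $f_{21}=Z_{21}$.
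\end{proof}

\begin{example}
Let $f=x_1y-yx_1$. Let $a,b$ be diagonal matrices whose diagonal entries $\alpha_i,\beta_k$ are non-zero and pairwise distinct, and let all entries of $v,\ph$ equal $1$. Then $\Cc(a)$ and $\Cc(b)$ consist of diagonal matrices, and \eqref{eq:R} says that $\xi Y=Y\eta$ for the Cauchy matrix $Y=((\alpha_i-\beta_k)^{-1})$. Hence the quadruple is regular.
\end{example}

Call two tuples $c,c'$ {\it disjoint} if $L(c,c')$ and $L(c',c)$ are invertible. Call two quadruples disjoint if their tuples $a\oplus b$ are disjoint.

\begin{lemma}\label{lem:glue}
\begin{itemize}
\item[(i)] Let $a=\bigoplus a^i$ and $b=\bigoplus b^k$, where all the tuples $a^i,b^k$ are pairwise disjoint, and write accordingly $v=(v^i)$, $\ph=(\ph^k)$. Then $\Rr(a,v;b,\ph)$ consists of the block diagonal pairs $(\bigoplus\xi_i,\bigoplus\eta_k)$ with $(\xi_i,\eta_k)\in\Rr(a^i,v^i;b^k,\ph^k)$ for all $i,k$.
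\item[(ii)] A direct sum of pairwise disjoint regular quadruples is regular.
\item[(iii)] If $(a,v;b,\ph)$ is regular, so is $(ta,v;tb,\ph)$ for every scalar $t\ne0$.
\item[(iv)] Let $c,c'$ have size at most $n$, with $g(c)$ invertible. Then for non-zero scalars $t,t'$ the operator $L(tc,t'c')$ is invertible unless $t'/t$ lies in a set of at most $dn^2$ elements.
\end{itemize}
\end{lemma}

\begin{proof}
(i) All the operators act blockwise, and $L^\vee(a)$, $L^\vee(b)$ are invertible on the off-diagonal blocks.

(ii) By (i), an element of $\Rr$ is a trivial pair $(c_iI,c_iI)$ on the $i$th summand. By \eqref{eq:eig}, the $c_i$ coincide.

(iii) The operators $L,A_j,B_j$ are homogeneous in $(a,b)$.

(iv) We have $L(tc,t'c')=t^dL(c,(t'/t)c')$. The polynomial $z\mapsto\Delta(c,zc')$ has degree at most $dn^2$ and does not vanish at $z=0$.
\end{proof}

\section{The determinant hypersurface}\label{s2}

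{\it Clock and shift matrices.} Let $q\in\Omega$, $q^N=1$. On a basis $(\mathbf e_i)_{i\in\Z/N}$ put $S\mathbf e_i=\mathbf e_{i+1}$ and $T\mathbf e_i=q^i\mathbf e_i$, so that $TS=qST$. For $h=(\alpha,\beta)\in(\Z/N)^2$ put $E_h=S^\alpha T^\beta$. If $q$ has order $N$, these matrices form a basis of $\Ma_N(\Omega)$. Let
$$
u_j=ST^j,\qquad \Pi=S^dT^{d(d+1)/2},\qquad \chi_j(h)=q^{\beta-j\alpha}.
$$
Then $E_hu_j=\chi_j(h)u_jE_h$. For a permutation $W=x_{i_1}\cdots x_{i_d}$ of $x_1\cdots x_d$ we have
$$
W(u)=q^{\nu(W)}\Pi,\qquad \nu(W)=\sum_r i_r(d-r),\qquad 0\le\nu(W)\le d^3 .
$$
By the rearrangement inequality,
\begin{equation}\label{eq:min}
\nu(W)>\nu(x_1\cdots x_d)\quad\text{for }W\ne x_1\cdots x_d.
\end{equation}
For $t=(t_1,\dots,t_d)$ write $tu=(t_ju_j)$ and $\chi(h)t=(\chi_j(h)t_j)$. Moving $E_h$ to the right, we obtain
\begin{equation}\label{eq:symbol}
L(u,tu)E_h=\Psi(\chi(h)t)\,\Pi E_h,\qquad \Psi(t)=\sum\la_{U,V}\,q^{\nu(UV)}t^V .
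\end{equation}
The polynomial $\Psi$ has degree at most one in each variable.

\begin{theorem}\label{th:reduced}
Let $\ell>2d^3$ be a prime different from $\ch K$, and let $a$ be a tuple of size $\ell$, generic over $K$. Then
\begin{itemize}
\item[(i)] $g(a)$ is invertible and $\dim\Cc(a)\le d\ell$;
\item[(ii)] the polynomials $\Delta(a,\cdot)$ and $\Delta(\cdot,a)$ are non-zero, and neither has a multiple irreducible factor over $\Omega$ which vanishes at $a$.
\end{itemize}
\end{theorem}

\begin{proof}
Take $N=\ell$. By \eqref{eq:min}, $\Psi(0)=\sum_U\la_{U,1}q^{\nu(U)}$ is a non-zero polynomial in $q$ of degree at most $d^3<\ell-1$. So we can choose $q$ of order $\ell$ with $\Psi(0)\ne0$. We first treat the special tuple $u$.

\begin{lemma}\label{lem:special}
Assertions {\rm(i)} and {\rm(ii)} hold with $u$ in place of $a$.
\end{lemma}

\begin{proof}
We have $g(u)=\Psi(0)\Pi$. For fixed $\alpha$, the expression $\Psi(\chi(\alpha,\beta))$ is a polynomial in $q^\beta$ of degree at most $d$ with non-zero constant term. So it vanishes for at most $d$ values of $\beta$, and (i) follows from \eqref{eq:symbol}.

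Up to a non-zero constant, $\Delta(u,tu)$ equals $\prod_h\Psi(\chi(h)t)\ne0$. Suppose that $\Phi^2$ divides $\Delta(u,\cdot)$ and $\Phi(u)=0$. Then $\Phi(tu)$ is a non-constant divisor of this product. Hence it is divisible by $\psi(\chi(h_0)t)$ for some $h_0$ and some irreducible factor $\psi$ of $\Psi$. Note that $\psi(0)\ne0$. Fix a non-constant monomial $t^J$ of $\psi$ and a variable $t_j$ occurring in it. This variable does not occur in $\Psi/\psi$.

Let $t^0$ be a general point of the hypersurface $\psi(\chi(h_0)t)=0$. Its coordinates are non-zero, and $\Phi(t^0u)=0$. We have $\Psi(\chi(h)t^0)=0$ exactly when $\psi(\chi(h_0)t)$ divides $\Psi(\chi(h)t)$. Looking at $t_j$ and at the constant terms, we see that this means $\psi(\chi(h)t)=\psi(\chi(h_0)t)$. Such $h$ form a coset $h_0+H$ of a subgroup $H$, and $\chi(k)^J=1$ for $k\in H$. Thus either $H=0$, or $H$ is the group of order $\ell$ generated by $k_0=(|J|,e(J))$.

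For $k\in H$ put
$$
\Psi_k(t)=\sum_{V=V'x_jV''}\la_{U,V}\,q^{\nu(UV)}\chi(k)^{V''}t^V .
$$
Then $\Psi_0=t_j\,\partial\Psi/\partial t_j\ne0$. If $H=0$, take $k=0$. If $H\ne0$, we claim that $\Psi_k\ne0$ for some non-zero $k\in H$, and we take this $k$. Indeed, $r\mapsto\Psi_{rk_0}$ is a linear combination of the characters $r\mapsto q^{ri}$ with
$$
i=e(J)|V''|-|J|e(V''),\qquad |i|<d^3 .
$$
There are fewer than $\ell$ of them, whereas the Fourier expansion of a non-zero function on $\Z/\ell$ supported at $0$ involves all $\ell$ characters.

The polynomial $\Psi_k$ is $t_j$ times a non-zero polynomial free of $t_j$, so it is not divisible by $\psi$. The same is true of $\Psi_0$. Hence
\begin{equation}\label{eq:nonzero}
\Psi_0(\chi(h)t^0)\ne0,\qquad \Psi_k(\chi(h)t^0)\ne0\qquad(h\in h_0+H).
\end{equation}

Consider the tuples $b$ given by $b_i=t^0_iu_i$ for $i\ne j$ and $b_j=t^0_ju_j(1+\sigma+\varepsilon E_k)$, where $\sigma,\varepsilon$ are variables; if $H=0$, put $\varepsilon=0$. Then
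$$
\Pi^{-1}L(u,b)E_h=\bigl(\Psi+\sigma\Psi_0\bigr)(\chi(h)t^0)\,E_h+\varepsilon\,\Psi_k(\chi(h)t^0)\,E_hE_k .
$$
At $\sigma=\varepsilon=0$ this operator is diagonal, with zeros exactly at $h\in h_0+H$. Further, $E_hE_k$ is a non-zero multiple of $E_{h+k}$, and for $H\neq0$ the map $h\mapsto h+k$ is an $\ell$-cycle on $h_0+H$. By \eqref{eq:nonzero}, the lowest homogeneous part of $\Delta(u,b)$ in $\sigma,\varepsilon$ is therefore
$$
c_1\sigma\quad(H=0),\qquad c_1\sigma^\ell+c_2\varepsilon^\ell\quad(H\ne0),
$$
with $c_1,c_2\ne0$. This form is square-free because $\ell\ne\ch K$. But it is divisible by the square of the lowest homogeneous part of $\Phi(b)$, which has positive degree. This is a contradiction.

For $\Delta(\cdot,u)$ we work with Laurent polynomials in $t$ and use the identity $t_1\cdots t_d\,L(t^{-1}u,u)=L(u,tu)$. It gives $\psi,h_0,j,t^0,H$ as before. Now put $a_i=(t_i^0)^{-1}u_i$ for $i\ne j$ and $a_j=(t_j^0)^{-1}(1+\sigma+\varepsilon E_k)u_j$. The role of $\Psi_k$ is played by
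$$
\Psi'_k(t)=\sum_{U=U'x_jU''}\la_{U,V}\,q^{\nu(UV)}\chi(-k)^{U'}t^V .
$$
These polynomials are free of $t_j$, and $\Psi_0'(0)=\Psi(0)\ne0$. So the choice of $k$, the inequalities \eqref{eq:nonzero} and the computation of the lowest homogeneous part carry over unchanged.
\end{proof}

It remains to see that (i) and (ii) are open conditions on $a$, defined over the algebraic closure of $K$. For (i) this is clear. For (ii), let $X$ be the set of pairs $(a,b)$ at which $\Delta$ and its partial derivatives in the entries of $b$ vanish. Since $\Omega$ is perfect, the assertion on $\Delta(a,\cdot)$ fails exactly when the fibre $X_a$ has a component of codimension at most one through $b=a$. This is a closed condition on $a$, because the local dimension of the fibres of a morphism of finite type is upper semicontinuous on the source \cite[13.1.3]{Gr}. The same applies to $\Delta(\cdot,a)$.
\end{proof}

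\begin{cor}\label{cor:poles}
Let $a$ be as in Theorem \ref{th:reduced}, and let $\Hh$ run over the irreducible components of the hypersurface $\{b\mid\Delta(a,b)=0\}$ which contain $a$.
\begin{itemize}
\item[(i)] For general $b\in\Hh$ there are a matrix $Y_b\ne0$ and a linear form $\mu_b\ne0$ such that $\adj L(a,b)(Z)=\mu_b(Z)Y_b$ for all $Z$.
\item[(ii)] Let $\xi\in\Cc(a)$. If $A_j(\xi)Y_b=0$ for all $j$, all $\Hh$ and general $b\in\Hh$, then $\xi=0$.
\end{itemize}
The same holds with the two arguments of $L$ interchanged and $B_j$ in place of $A_j$.
\end{cor}

\begin{proof}
(i) The adjugate of a singular operator has rank at most one. If it vanished along $\Hh$, so would the differential of $\Delta(a,\cdot)$, and $\Hh$ would be a multiple component.

(ii) The entries of $A_j(\xi)\adj L(a,b)$ are polynomials in $b$ which vanish on every $\Hh$. These components are simple, so the entries are divisible by $\Delta(a,b)$ in the local ring of the point $b=a$. Thus $M_j=A_j(\xi)L(a,b)^{-1}$ is regular at $b=a$. By Lemma \ref{lem:sum},
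$$
\sum_j\bigl(a_jM_j(Z)-M_j(Z)b_j\bigr)=-\xi Z\qquad\text{for all }Z.
$$
At $b=a$ the left-hand side is a sum of commutators. Hence $\tr(\xi Z)=0$ for all $Z$, and $\xi=0$. For $B_j$ use the second identity of Lemma \ref{lem:sum}.
\end{proof}

\section{General constants}\label{s3}

\begin{theorem}\label{th:generic}
There is $N_0=O(m^{11})$ such that regular quadruples of type $(n_1,n_2)$ exist over $\Omega$ for all $n_1,n_2\ge N_0$.
\end{theorem}

\begin{proof}
Fix a prime $\ell$ as in Theorem \ref{th:reduced}. We write $P=(a,v)$ and $Q=(b,\ph)$ for data of size $\ell$, and $\Rr(P;Q)$ for $\Rr(a,v;b,\ph)$.

\begin{lemma}\label{lem:sep}
\begin{itemize}
\item[(i)] Let $P$ be generic over $K$, let $F\supset K(P)$, and let $Q$ be generic over $F$. If $\xi\in\Ma_\ell(F)$ and $(\xi,0)\in\Rr(P;Q)$, then $\xi=0$. The same holds with the two sides interchanged.
\item[(ii)] Let $(P,Q)$ be generic over $F\supset K$. If $\xi\in\Ma_\ell(F(P))$, $\eta\in\Ma_\ell(F(Q))$ and $(\xi,\eta)\in\Rr(P;Q)$, then $(\xi,\eta)$ is a trivial pair $(cI,cI)$ with $c\in F$.
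\end{itemize}
\end{lemma}

\begin{proof}
Let $\Hh$ be one of the components in Corollary \ref{cor:poles}. The vectors $w$ such that $\adj L(a,b)(w\ph)$ vanishes for all $b\in\Hh$ and all $\ph$ form a proper subspace, defined over the algebraic closure of $K(a)$. Therefore, if $w$ is generic over $K(a)$,
\begin{equation}\label{eq:mu}
\mu_b(w\ph)\ne0\quad\text{for general }(b,\ph)\in\Hh\times\Omega^\ell .
\end{equation}

(i) Since $Q$ is generic over $F$, equations \eqref{eq:R} hold identically in $(b,\ph)$. Restrict them to $\Hh\times\Omega^\ell$. By \eqref{eq:mu} we get $A_j(\xi)Y_b=0$, and Corollary \ref{cor:poles} gives $\xi=0$.

(ii) By \eqref{eq:eig}, $\xi v=cv$ and $\ph\eta=c\ph$ for some $c$, and $c\in F(P)\cap F(Q)=F$. Regard $\xi=\xi(a,v)$ and $\eta=\eta(b,\ph)$ as rational functions over $F$. Let $v'$ be generic over $F(P)$. For $w=v$ and for $w=v'$ we have the identities in $(b,\ph)$
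$$
\bigl(A_j(\xi(a,w))+B_j(\eta(b,\ph))\bigr)\adj L(a,b)(w\ph)=0.
$$
A common denominator of the entries of $\eta$ is a non-zero polynomial over $F$. It does not vanish identically on $\Hh\times\Omega^\ell$, because $\Hh$ contains the point $a$, which is generic over $F$. So we may restrict the identities to $\Hh\times\Omega^\ell$. By \eqref{eq:mu}, at a general point we obtain
$$
A_j(\xi(a,v))Y_b=-B_j(\eta(b,\ph))Y_b=A_j(\xi(a,v'))Y_b .
$$
Both $\xi(a,v)$ and $\xi(a,v')$ lie in $\Cc(a)$, so they are equal by Corollary \ref{cor:poles}. Hence $\xi(a,v)v'=cv'$. As $v'$ is generic over $F(P)$, this gives $\xi=cI$. In the same way $\eta=cI$.

If $c\ne0$, then $0=L^\vee(a)I=\sum_W\tau_WW(a)$, so $\sum\tau_WW$ is an identity of $\Ma_\ell(\Omega)$. Since $\ell>d$, we may substitute the matrix units $e_{12},e_{23},\dots,e_{d,d+1}$ in any order, and all $\tau_W$ vanish. Thus $f$ is traceless and the pair is trivial.
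\end{proof}

Let $P_1,P_2,\dots,Q_1,Q_2,\dots$ be jointly generic over $K$. Denote by $\Ss_{r,s}$ the space of families $(\xi_1,\dots,\xi_r;\eta_1,\dots,\eta_s)$ such that $(\xi_i,\eta_k)\in\Rr(P_i;Q_k)$ for all $i,k$. Call a family trivial if all these pairs are trivial.

\begin{lemma}\label{lem:stab}
If $r,s\ge3d^2\ell^2$, then $\Ss_{r,s}$ consists of trivial families.
\end{lemma}

\begin{proof}
Put $\rho=d\ell$. Fix $i$, and let $\Cc_k$ be the space of $\xi\in\Cc(a^i)$ with $(\xi,0)\in\Rr(P_i;Q_1)\cap\dots\cap\Rr(P_i;Q_k)$, where $P_i=(a^i,v^i)$. It is defined over $K(P_i,Q_1,\dots,Q_k)$. If $\Cc_k\ne0$, then Lemma \ref{lem:sep}(i), applied to a non-zero element rational over this field, shows that $\Cc_{k+1}\ne\Cc_k$. Since $\dim\Cc_0\le\rho$, we get $\Cc_\rho=0$.

Thus each $\xi_i$ is determined by $\eta_1,\dots,\eta_\rho$. Likewise, each $\eta_k$ is determined by $\xi_1,\dots,\xi_\rho$. So the restriction maps $\Ss_{r',s'}\to\Ss_{r,s}$ are injective for $r'\ge r\ge\rho$, $s'\ge s\ge\rho$. As $\dim\Ss_{\rho,\rho}\le2\rho^2$, there is $r$ with $\rho\le r\le3\rho^2$ for which $\Ss_{r+1,r+1}\to\Ss_{r,r}$ is bijective. It suffices to show that this $\Ss_{r,r}$ consists of trivial families.

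The space $\Ss_{r,r}$ is spanned by elements rational over the field $F$ generated over $K$ by $P_1,\dots,P_r,Q_1,\dots,Q_r$. Take such an element and extend it to $\Ss_{r+1,r+1}$. The matrix $\xi_{r+1}$ is the unique solution of the linear system
$$
(\xi,\eta_k)\in\Rr(P_{r+1};Q_k),\qquad k\le r,
$$
so its entries lie in $F(P_{r+1})$. Similarly, the entries of $\eta_{r+1}$ lie in $F(Q_{r+1})$. By Lemma \ref{lem:sep}(ii), after subtracting a trivial family defined over $F$ we have $\xi_{r+1}=\eta_{r+1}=0$. Now $(\xi_i,0)\in\Rr(P_i;Q_{r+1})$ and $\xi_i\in\Ma_\ell(F)$ for $i\le r$. So $\xi_i=0$ by Lemma \ref{lem:sep}(i), and in the same way $\eta_k=0$.
\end{proof}

The tuples occurring in the $P_i$ and $Q_k$ are pairwise disjoint, and $g$ is invertible at each of them, by Theorem \ref{th:reduced}. By Lemmas \ref{lem:glue}(i) and \ref{lem:stab}, their direct sums give regular quadruples of type $(r\ell,s\ell)$ for all $r,s\ge3d^2\ell^2$.

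By Bertrand's postulate, the interval $(2d^3,16d^3]$ contains three primes. Two of them, $\ell$ and $\ell'$, differ from $\ch K$. By Lemma \ref{lem:glue}(iii),(iv), two regular quadruples become disjoint after one of them is rescaled, and then their sum is regular. So all types $(r\ell+r'\ell',s\ell+s'\ell')$ with $r,s\ge3d^2\ell^2$ and $r',s'\ge3d^2\ell'^2$ occur. We may therefore take $N_0=6d^2(16d^3)^3+(16d^3)^2$.
\end{proof}

\section{Non-scalar values}\label{s4}

\begin{theorem}\label{th:nonscalar}
There is an absolute constant $C$ such that the following hold for every field $K$ and every $n\ge Cm^{12}$.
\begin{itemize}
\item[(i)] If $f$ is traceless, every non-scalar matrix in $\ssl_n(K)$ belongs to $f(\Ma_n(K))$.
\item[(ii)] If $f$ is not traceless and $\Dd$ is a division ring whose centre contains $K$, every non-central element of $\Ma_n(\Dd)$ belongs to $f(\Ma_n(\Dd))$.
\end{itemize}
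\end{theorem}

\begin{proof}
We need regular quadruples over $K$ itself, and a normal form for the given matrix.

\begin{lemma}\label{lem:descent}
If $C$ is large enough, $n=n_1+n_2\ge Cm^{12}$ and $n_1,n_2\ge n/3$, then there is a regular quadruple of type $(n_1,n_2)$ over $K$.
\end{lemma}

\begin{proof}
Consider any type whose two entries are at least $N_0$ and have sum at most $n$. The space $\Rr$ is defined by a linear system in at most $n^2$ unknowns. Its coefficients are polynomials over $K$ in $(a,v;b,\ph)$ of degree at most $dn^2+2$, and trivial pairs always solve it. Choose a non-zero minor of maximal size of this system at a regular quadruple given by Theorem \ref{th:generic}. Multiply it by $\det g(a)\det g(b)\Delta(a,b)\Delta(b,a)$ and by coordinates of $v$ and $\ph$. We get a non-zero polynomial over $K$, of degree less than $n^5$, which is non-zero only at regular quadruples. Hence regular quadruples of this type exist over every extension of $K$ with at least $n^5$ elements. This settles the case of infinite $K$.

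Let $|K|=\kappa<\infty$. Put $s=\lceil12\log_2n\rceil$, and let $K_1,K_2$ be the extensions of $K$ of degrees $s$ and $s+1$. For large $C$ we have $n/3\ge(2s+1)N_0+s(s+1)$, so
$$
n_i=s\,n_i'+(s+1)\,n_i'',\qquad n_i',n_i''\ge N_0\qquad(i=1,2).
$$
Choose regular quadruples $\mathbf q_1$ over $K_1$ and $\mathbf q_2$ over $K_2$, of types $(n_1',n_2')$ and $(n_1'',n_2'')$. We rescale them so that their $2s+1$ Galois conjugates over $K$ are pairwise disjoint.

Let $E$ be $K_1$ or $K_2$, let $\delta=[E:K]$, and rescale the corresponding quadruple by $t\in E^*$. By Lemma \ref{lem:glue}(iv) and Galois symmetry, its conjugates are pairwise disjoint provided that, for each $0<i<\delta$, the element $t^{\kappa^i-1}$ avoids a set of at most $dn^2$ values. The non-empty fibres of $t\mapsto t^{\kappa^i-1}$ on $E^*$ have $\kappa^{\gcd(i,\delta)}-1\le|E|^{1/2}$ elements. Once $\mathbf q_1$ has been rescaled, disjointness from its conjugates excludes at most $2\delta dn^2$ further values of $t\in K_2^*$. In each case at most $3(s+1)dn^2|E|^{1/2}$ values are excluded. This is less than $|E|-1$, since $|E|^{1/2}\ge n^6$.

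By Lemma \ref{lem:glue}(ii), the direct sum of all the conjugates is regular of type $(n_1,n_2)$. In suitable bases it is defined over $K$. Indeed, the sum of the conjugates of a quadruple $(a,v;b,\ph)$ over $E$ is obtained by extension of scalars from $(a,v;b,\operatorname{Tr}_{E/K}\circ\,\ph)$, where the two $E$-spaces are regarded as $K$-spaces.
\end{proof}

\begin{lemma}\label{lem:corner}
Let $\Dd$ be a division ring, let $Z$ be a non-central endomorphism of the right vector space $\Dd^n$, and let $1\le k\le n-2$. Then there is a subspace $M$ of dimension $k$ or $k+1$ with $\dim(M+ZM)/M=1$.
\end{lemma}

\begin{proof}
Starting from $M_0=0$, construct subspaces $M_i$ of dimension $i$ with $\dim(M_i+ZM_i)/M_i\le1$ as follows. If $M_i$ is not invariant, put $M_{i+1}=M_i+ZM_i$; otherwise add any new vector.

If $M_k$ is not invariant, take $M=M_k$. If it is invariant and $Zw\notin M_k+w\Dd$ for some $w$, take $M=M_k+w\Dd$. In the remaining case $Z$ preserves every line in $\Dd^n/M_k$. This space has dimension at least two, so $Z$ acts on it as a central scalar $c$. Then $Z-c\ne0$ maps $\Dd^n$ into $M_k$. Choose $w$ outside the two proper subspaces $M_k$ and $\ker(Z-c)$, and a hyperplane $M'$ of $M_k$ not containing $(Z-c)w$. For $M=M'+w\Dd$ we have $M+ZM=M_k+w\Dd$, as required.
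\end{proof}

Let $Z$ be as in the theorem, with $\Dd=K$ in case (i). Apply Lemma \ref{lem:corner} with $k=\lfloor n/2\rfloor$, and put $n_2=\dim M$, $n_1=n-n_2$. In a basis whose last $n_2$ vectors span $M$, the block $Z_{12}$ has rank one. Let $(a,v;b,\ph)$ be given by Lemma \ref{lem:descent}. Any two matrices of rank one are equivalent, so after changing bases in the two blocks we have $Z_{12}=v\ph$. Now Proposition \ref{pr:solve} applies. Since the image of $f$ is invariant under conjugation, the theorem follows.
\end{proof}

\section{Scalar values}\label{s5}

General constants cannot be expected to give scalar values.

\begin{example}
For $f=x_1x_2y-yx_2x_1$ one has $\tr(x_2f)=0$ identically. So $f=I$ forces $\tr x_2=0$, although $f$ is not traceless.
\end{example}

Denote by $\Nn$ the set of $n$ such that $I_n\in f(\Ma_n(K))$. For $n\in\Nn$ every scalar matrix is a value. The set $\Nn$ is closed under addition. If $I_n$ is a value over an extension of $K$ of degree dividing $r$, then $rn\in\Nn$.

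For traceless $f$ we keep the previous names of the variables. Otherwise we rename $x_1,\dots,x_d$ so that $\tau_{x_1\cdots x_d}\ne0$. Put
$$
G(z;s,t)=\sum\la_{U,V}\,z^{\nu(VU)}s^{|V|}t^{e(V)} .
$$
Then $G(z;1,1)=\sum_W\tau_Wz^{\nu(W)}$ has degree at most $d^3$. By \eqref{eq:min}, it is non-zero exactly when $f$ is not traceless. In the notation of Section \ref{s2}, the matrix $U(u)\Pi^{-1}V(u)$ is conjugate, hence equal, to the scalar $V(u)U(u)\Pi^{-1}=q^{\nu(VU)}$. Therefore
\begin{equation}\label{eq:G}
f(u_1,\dots,u_d,\Pi^{-1}E_h)=G(q;q^\beta,q^{-\alpha})\,E_h,\qquad h=(\alpha,\beta).
\end{equation}

The first part of the next proposition is a finite-dimensional counterpart of the theorem of Vitas \cite{V1} that multilinear polynomials are surjective on Weyl algebras.

\begin{prop}\label{pr:charp}
Let $\ch K=p>0$.
\begin{itemize}
\item[(i)] If $p^k>2d$, then $p^k\in\Nn$.
\item[(ii)] If $N=p^r-1>d^3$, then $pNr\in\Nn$. If moreover $f$ is not traceless, then $Nr\in\Nn$.
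\end{itemize}
\end{prop}

\begin{proof}
(i) Write $x_m=y$. Give $x_1,\dots,x_d$ degree $1$ and $x_m$ degree $-d$. For a monomial $\omega$ of $f$ with coefficient $\la_\omega$, let $\pi_\omega(j)\in[-d,d]$ be the total degree of the letters to the right of $x_j$. If $\omega=UyV$, the letters of $V$ receive the values $|V|-1,\dots,0$ and those of $U$ the values $-1,\dots,-|U|$, from left to right. So $\pi_\omega$ determines $\omega$, and the polynomial
$$
\Gamma(w)=\sum_\omega\la_\omega\prod_{j=1}^m(1+w_j)^{\pi_\omega(j)+d}
$$
is non-zero. Let $\gamma\prod w_j^{\epsilon_j}$ be a non-zero term of $\Gamma$ of least total degree. Since $\epsilon_j\le2d<p^k$, the function $i\mapsto\binom{i+d}{\epsilon_j}\in\F_p$ has period $p^k$. On a basis $(\mathbf e_i)_{i\in\Z/p^k}$ put
$$
x_j\mathbf e_i=\binom{i+d}{\epsilon_j}\mathbf e_{i+\deg x_j}.
$$
Then $f$ multiplies $\mathbf e_i$ by the coefficient of $\prod w_j^{\epsilon_j}$ in $\Gamma(w)\prod_j(1+w_j)^i$. By minimality this coefficient is $\gamma$. Hence $f=\gamma I$.

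(ii) We use matrices of size $N$ with $q\in\F_{p^r}^*$, over the compositum of $K$ and $\F_{p^r}$. Its degree over $K$ divides $r$. If $f$ is not traceless, choose $q$ with $G(q;1,1)\ne0$ and apply \eqref{eq:G} with $h=0$.

Let $f$ be traceless. Take $X,Y\in\Ma_p(\F_p)$ with $XY-YX=I$, namely, differentiation and multiplication by $z$ on $\F_p[z]/(z^p)$. Substitute $x_1=u_1\otimes X$, $x_j=u_j\otimes I$ for $j>1$, and $y=\Pi^{-1}\otimes Y$. The value is $I\otimes(\gamma XY+\gamma'YX)$, where
$$
\gamma=\sum_{x_1\text{ occurs in }U}\la_{U,V}\,q^{\nu(VU)},\qquad \gamma+\gamma'=G(q;1,1)=0.
$$
So the value is $\gamma I$. By \eqref{eq:min}, the coefficient of $q^{\nu(x_1\cdots x_d)}$ in the polynomial defining $\gamma$ is $\la_{x_1\cdots x_d,1}\ne0$. As $N>d^3$, we can choose $q$ with $\gamma\ne0$.
\end{proof}

Over $\Q$ or $\mathbb R$, adjoining roots of unity in this way gives only even sizes. To reach odd sizes, we use roots of unity only to show that a certain determinant defined over $K$ is not identically zero.

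\begin{prop}\label{pr:char0}
Let $\ch K=0$, and suppose that $f$ is not traceless. Then $\ell^2\in\Nn$ for two distinct primes $\ell=O(m^6\log m)$.
\end{prop}

\begin{proof}
The polynomial $G$ has at most $B=(d^3+1)(d+1)(d^2+1)$ terms.

\begin{lemma}\label{lem:roots}
For all but at most $B$ primes $\ell>B$, we have $G(q;s,t)\ne0$ whenever $q$ has order $\ell^2$ and $s^\ell=t^\ell=1$.
\end{lemma}

\begin{proof}
Let $\theta_1,\dots,\theta_k$ be a basis of the $\Q$-span of the coefficients of $G$, so $k\le B$. Write $G=\sum\theta_iG_i$ with $G_i$ over $\Q$. For $\ell>B$ and $q,s,t$ as in the statement, we claim that the vector $\mathbf r=(G_i(q;s,t))_i$ is non-zero.

We use the simplest case of the theory of vanishing sums of roots of unity (cf.\ \cite{Ma}). The minimal polynomial of $q$ is $\sum_{j<\ell}z^{j\ell}$. So the kernel of the evaluation map on the group algebra $\Q[\langle q\rangle]$ consists of the functions which are constant on the cosets of $\langle q^\ell\rangle$. In particular, it has no non-zero element with fewer than $\ell$ terms. Thus, if $G_i(q;s,t)=0$, this equality already holds in the group algebra. Passing to $\Q[\langle q\rangle/\langle q^\ell\rangle]$ and using $d^3<\ell$, we get $G_i(z;1,1)=0$. This cannot hold for all $i$, which proves the claim.

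If $G(q;s,t)=0$, then $\mathbf r$ lies in the hyperplane $\sum\theta_ir_i=0$, which contains no non-zero rational vector. Choose one such vector $\mathbf r_\ell$ for each exceptional prime. It suffices to show that these vectors are linearly independent. Suppose that $\mathbf r_\ell$ lies in the span of the others. Every automorphism of $\Q(q)$ extends to one which fixes all roots of unity of order prime to $\ell$. So all conjugates of $\mathbf r_\ell$ lie in that span, and hence in the hyperplane. Then so do the rational vectors $\operatorname{Tr}_{\Q(q)/\Q}(c\,\mathbf r_\ell)$, $c\in\Q(q)$. They are not all zero, which is a contradiction.
\end{proof}

Let $\ell$ be a non-exceptional prime, let $N=\ell^2$, and let $q$ have order $N$. The matrices $S^\ell$ and $T^\ell$ commute, have finite order, and generate an algebra of dimension $N$. After a change of basis in $\Omega^N$, this is the algebra of all diagonal matrices. It is normalized by every $E_h$, so the $E_h$ become monomial matrices. Let $\mathcal M_h$ be the span of the $E_{h'}$ with $h'\equiv h\pmod\ell$. It is the product of $E_h$ and the diagonal algebra. Hence it is spanned by $N$ matrix units, and in particular it is defined over $K$.

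Put $h_*=-(d,d(d+1)/2)$. For $a_j\in\mathcal M_{(1,j)}$, the operator $L(a,a)$ maps $\mathcal M_{h_*}$ to $\mathcal M_0$. In the bases of matrix units, the determinant of this map is a polynomial over $K$ in the entries of $a$. By \eqref{eq:G} and Lemma \ref{lem:roots}, it does not vanish at $a=u$. As $K$ is infinite, it is non-zero at some $a$ with entries in $K$. Since $I\in\mathcal M_0$, the equation $L(a,a)Y=I$ then has a solution over $K$. So $\ell^2\in\Nn$.

Two of the first $B+2$ primes exceeding $B$ are non-exceptional, and they are $O(B\log B)$ by Chebyshev's estimate.
\end{proof}

\begin{theorem}\label{th:main}
There are an absolute constant $C$ and a function $N(m)$ such that the following hold for every field $K$ and every non-zero multilinear polynomial $f$ of degree $m$ over $K$.
\begin{itemize}
\item[(i)] If $n\ge Cm^{12}$, then $f(\Ma_n(K))\supseteq\ssl_n(K)$, with equality if $f$ is traceless.
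\item[(ii)] If $f$ is not traceless and $n\ge N(m)$, then $f(\Ma_n(K))=\Ma_n(K)$. For $\ch K=0$ this holds for all $n\ge Cm^{25}$.
\end{itemize}
\end{theorem}

\begin{proof}
We take $N(m)\ge Cm^{12}$. By Theorem \ref{th:nonscalar}, only non-zero scalar matrices remain to be considered.

(i) Such matrices lie in $\ssl_n(K)$ only if $\ch K=p$ divides $n$. If $p>2d$, then $p\in\Nn$ by Proposition \ref{pr:charp}(i), so $n\in\Nn$. Let $p\le2d$. Take the least $k$ with $p^k>2d$, and the least $r$ prime to $p$ with $N=p^r-1>d^3$. Then $p^k=O(m^2)$ and $pNr=O(m^7)$. Both numbers lie in $\Nn$, and their greatest common divisor is $p$. So $\Nn$ contains every multiple of $p$ exceeding their product.

(ii) The set $\Nn$ contains two coprime numbers. In characteristic zero this is Proposition \ref{pr:char0}, and their product is $O(m^{25})$. In characteristic $p$ it is Proposition \ref{pr:charp} with $r$ prime to $p$.

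It remains to bound the two numbers in terms of $m$ alone. Suppose that for each $i$ there are a field $K_i$ and a non-traceless $f_i$ of degree $m$ over $K_i$ whose set $\Nn$ contains no two coprime numbers below $i$. A non-principal ultraproduct of the $f_i$ is a non-traceless polynomial over the ultraproduct of the $K_i$. Its set $\Nn$ contains coprime numbers $n',n''$. The condition $n',n''\in\Nn$ is first-order in the coefficients, so by \L o\'s's theorem it holds for infinitely many $f_i$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:div}
If $f$ is not traceless and $n\ge N(m)$, then $f(\Ma_n(\Dd))=\Ma_n(\Dd)$ for every division ring $\Dd$ whose centre contains $K$. In particular, there is an absolute constant $n_0$ such that for $n\ge n_0$ every $n\times n$ matrix over any division ring is a product of two additive commutators.
\end{cor}

\begin{proof}
Non-central matrices are covered by Theorem \ref{th:nonscalar}(ii). Central ones are obtained from a solution of $f=I$ over $K$ by rescaling one variable. The polynomial $[x_1,x_2][x_3,y]$ is not traceless in any characteristic, since no two of its four monomials are cyclic shifts of each other.
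\end{proof}

Bre\v sar, Gardella and Thiel \cite{BGT} proved the assertion on products of two commutators for all $n\ge2$ when the centre is infinite. The case of a finite centre is recorded as open in \cite{BM} and \cite{LS}, and Corollary \ref{cor:div} settles it for large $n$.

\begin{cor}
A non-zero multilinear Lie polynomial of degree $m$ induces a surjective map $\ssl_n(K)^m\to\ssl_n(K)$ whenever $n\ge Cm^{12}$ and $\ch K$ does not divide $n$.
\end{cor}

\begin{proof}
For $m\ge2$, such a polynomial is a non-zero traceless associative polynomial, so Theorem \ref{th:main}(i) applies. Its value does not change when scalar matrices are added to the arguments, so the arguments may be taken in $\ssl_n(K)$.
\end{proof}

\begin{remark}
The compactness argument is needed in one situation only: the value is scalar, $f$ is not traceless, and the characteristic is a large prime not dividing $n$. Everywhere else our bounds are polynomial in $m$. We do not know whether $N(m)$ can be taken polynomial uniformly in the characteristic.
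\end{remark}

\begin{remark}
We have not tried to optimize the exponents. The construction uses many blocks, on none of which $f$ is an identity. Reaching Mesyan's threshold $n\ge m-1$ would therefore require a different source of regular quadruples.
\end{remark}

\begin{thebibliography}{KMRY}

\bibitem[AM]{AM} A. A. Albert, B. Muckenhoupt, {\it On matrices of trace zero}, Michigan Math. J. {\bf 4} (1957), 1--3.

\bibitem[As]{As} {\it Asymptotic L'vov--Kaplansky conjecture}, preprint, 2026, arXiv:2612.07291.

\bibitem[BGT]{BGT} M. Bre\v sar, E. Gardella, H. Thiel, {\it Products of commutators in matrix rings}, Canad. Math. Bull. {\bf 68} (2025).

\bibitem[BM]{BM} M. Bre\v sar, C. Mart\'\i nez, {\it Waring problems across algebra}, preprint, 2026, arXiv:2603.07033.

\bibitem[BV]{BV} M. Bre\v sar, J. Vol\v ci\v c, {\it Matrix evaluations of noncommutative rational functions and Waring problems}, Selecta Math. (N.S.) (2025).

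\bibitem[BW]{BW} D. Buzinski, R. Winstanley, {\it On multilinear polynomials in four variables evaluated on matrices}, Linear Algebra Appl. {\bf 439} (2013), 2712--2719.

\bibitem[DK]{DK} K. J. Dykema, I. Klep, {\it Instances of the Kaplansky--Lvov multilinear conjecture for polynomials of degree three}, Linear Algebra Appl. {\bf 508} (2016), 272--288.

\bibitem[FMS]{FMS} P. S. Fagundes, T. C. de Mello, P. H. S. dos Santos, {\it On the Mesyan conjecture}, Turkish J. Math. {\bf 46} (2022), 1794--1808.

\bibitem[GKP]{GKP} N. Gordeev, B. Kunyavski\u\i, E. Plotkin, {\it Word maps, word maps with constants and representation varieties of one-relator groups}, J. Algebra {\bf 500} (2018), 390--424.

\bibitem[Gr]{Gr} A. Grothendieck, {\it \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES {\bf 28} (1966).

\bibitem[KMR]{KMR} A. Kanel-Belov, S. Malev, L. Rowen, {\it The images of non-commutative polynomials evaluated on $2\times2$ matrices}, Proc. Amer. Math. Soc. {\bf 140} (2012), 465--478.

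\bibitem[KMRY]{KMRY} A. Kanel-Belov, S. Malev, L. Rowen, R. Yavich, {\it Evaluations of noncommutative polynomials on algebras: methods and problems, and the L'vov--Kaplansky conjecture}, SIGMA {\bf 16} (2020), Paper No. 071.

\bibitem[LS]{LS} T.-K. Lee, T. N. Son, {\it On the structural behavior of images of polynomials}, preprint, 2026, arXiv:2605.04464.

\bibitem[Ma]{Ma} H. B. Mann, {\it On linear relations between roots of unity}, Mathematika {\bf 12} (1965), 107--117.

\bibitem[Me]{Me} Z. Mesyan, {\it Polynomials of small degree evaluated on matrices}, Linear Multilinear Algebra {\bf 61} (2013), 1487--1495.

\bibitem[Sh]{Sh} K. Shoda, {\it Einige S\"atze \"uber Matrizen}, Japan. J. Math. {\bf 13} (1936), 361--365.

\bibitem[V1]{V1} D. Vitas, {\it Multilinear polynomials are surjective on algebras with surjective inner derivations}, J. Algebra {\bf 565} (2021), 255--281.

\bibitem[V2]{V2} D. Vitas, {\it Images of multilinear polynomials in the algebra of finitary matrices contain trace zero matrices}, Linear Algebra Appl. {\bf 626} (2021), 221--233.

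\bibitem[V3]{V3} D. Vitas, {\it The L'vov--Kaplansky conjecture for polynomials of degree three}, Linear Algebra Appl.

\end{thebibliography}

\end{document}
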